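\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\h}{\mathbf{h}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\bth}{\boldsymbol{\theta}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ve}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{thm}{Theorem}
\newtheorem{pro}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{notat}{Notation}

\begin{document}

\title{Search bounds for cubic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

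\begin{abstract}
A search bound is obtained for the integer solutions of an arbitrary cubic equation in at least $19$ essential variables. It is polynomial in the height unless the cubic part is the product of a linear form and a semidefinite quadratic form. In that case the bound is exponential, and examples show that it has to be.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $f\in\Z[X_1,\ldots,X_n]$ be a polynomial of degree $d$, not necessarily homogeneous, and let $\|f\|$ be the largest modulus of its coefficients. When $f$ has an integer zero, we write $\Lambda(f)$ for the least value of $\max_i|x_i|$ among all such zeros $\x$. Following Masser \cite{masser}, a computable upper bound for $\Lambda(f)$ in terms of $n$, $d$ and $\|f\|$ is called a search bound. It reduces the solubility of $f=0$ to a finite computation. We write $\nu(f)$ for the number of essential variables, that is, the dimension of the space spanned by the first partial derivatives of $f$.

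For $d=1$ a polynomial search bound comes from linear algebra. For $d=2$ the first search bound is due to Siegel \cite{siegel}. One has $\Lambda(f)\ll_n\|f\|^{O_n(1)}$ when $\nu(f)\ge3$, by work of Kornhauser \cite{korn5} and Dietmann \cite{dietmann}, whereas Pell's equation forces an exponential bound when $\nu(f)=2$. For $d\ge4$ there is no search bound in general, however large $\nu(f)$ is required to be. Indeed Matiyasevich's theorem, with Skolem's reduction, gives an undecidable family of sums of squares of quadratic polynomials, to which one may add squares of new variables.

This leaves $d=3$. Search bounds exist in two variables \cite{masser3}, but in three or more variables no general decision procedure is known (see \cite{GR}). Let $C$ be the cubic part of $f$, and let $h(C)$ be the least codimension of a rational subspace on which $C$ vanishes. Call $f$ \emph{locally soluble} if it has a zero in $\Z_p^n$ for every prime $p$. Davenport and Lewis \cite{DL} proved that a locally soluble $f$ has an integer zero when $h(C)\ge17$. Watson \cite{watson3} did the same when $\nu(f)=n\ge15$ and $4\le h(C)\le n-3$, and Browning and Heath-Brown \cite{BHB} when $C$ is non-singular and $n\ge10$. Some such hypothesis is needed, since Watson's polynomial
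\begin{equation}\label{eq:watson}
(2X_1-1)(1+X_1^2+\cdots+X_n^2)+X_1X_2
\end{equation}
is locally soluble for $n\ge5$ but has no integer zero.

Less is known about the size of solutions. Browning, Dietmann and Elliott \cite{BDE} gave a polynomial bound for the least non-trivial zero of a cubic form in at least $17$ variables. Bernert \cite{bernert} lowered $17$ to $14$ and took up the inhomogeneous problem. He showed that a non-degenerate, locally soluble $f$ with $h(C)\ge14$ has an integer zero, with
$$
\Lambda(f)\ll\|f\|^{6407n^2}.
$$
Together with Watson's theorem this gives solubility whenever $h(C)\ge4$ and $\nu(f)\ge16$, and Bernert asks whether that result can also be made uniform in the coefficients.

Our aim is to remove the hypothesis on $h(C)$ altogether. We say that $C$ is \emph{exceptional} if it is the product of a rational linear form and a semidefinite quadratic form.

\begin{thm}\label{t:poly}
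Let $f\in\Z[X_1,\ldots,X_n]$ be a cubic polynomial with $\nu(f)\ge19$, whose cubic part is not exceptional. If $f$ has an integer zero, then
$$
\Lambda(f)\le(2\|f\|)^{c_n},
$$
where $c_n$ depends only on $n$.
\end{thm}

Exceptional forms have $h(C)=1$. Theorem \ref{t:poly} therefore answers Bernert's question for $\nu(f)\ge19$, and it applies also when $h(C)\le3$, where local solubility need not imply solubility. The exceptional case is covered by a weaker estimate.

\begin{thm}\label{t:exp}
Let $f\in\Z[X_1,\ldots,X_n]$ be any cubic polynomial with $\nu(f)\ge19$. If $f$ has an integer zero, then
$$
\Lambda(f)\le\exp\big((2\|f\|)^{c_n}\big).
$$
\end{thm}

The constants $c_n$ are effectively computable. The next result shows that the exception in Theorem \ref{t:poly} cannot be dropped, and that Theorem \ref{t:exp} is best possible apart from the value of $c_n$.

\begin{thm}\label{t:lower}
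For every $n\ge3$ there are infinitely many cubic polynomials $f\in\Z[X_1,\ldots,X_n]$, with non-degenerate cubic part, which have integer zeros and satisfy
$$
\Lambda(f)\ge\exp\big(\tfrac12\|f\|^{1/2}\big).
$$
\end{thm}

We have not computed $c_n$, and Bernert's explicit exponent is to be preferred where it applies. We also leave his question open for $16\le\nu(f)\le18$.

When $C$ vanishes on a large subspace, the hypersurface $f=0$ is fibred into quadrics. This was exploited by Watson \cite{watson3}, and more recently by Kumaraswamy and Rome \cite{KR}. There are two obstacles to extracting a search bound from it. The first is that a small value of $h(C)$ does not by itself bound the height of the subspace. Here we use the dichotomy of \cite{BDE}, in the form given to it by Bernert: either the Hessian of $C$ behaves well up to a fixed power of $\|f\|$, which suffices for the circle method with a truncated singular series, or Davenport's geometric argument produces a subspace of polynomial height. The second obstacle is that the locally soluble fibres may be constrained by reciprocity laws. We use the given zero, whatever its size, only to single out a ray class in a field of degree at most $3$. A prime ideal of small norm in this class then leads to a fibre of small height.

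\begin{notat}
We put $M=2\|f\|$ and $|\x|=\max_i|x_i|$. The letter $c$ denotes a positive constant depending only on $n$, which may change from one occurrence to the next. Implied constants may depend on $n$, and on $\ve$ where it appears. A rational number is \emph{small} if its numerator and denominator have modulus at most $M^c$. A vector, or a polynomial of bounded degree in boundedly many variables, is small if its coefficients are small. A subspace is small if it has a small basis. For a symmetric matrix $A$ we write $A[\y]=\y^TA\y$.
\end{notat}

\section{Skeleton of the proofs}

The elementary properties of small objects are collected in \S\ref{s:elem}. A small unimodular substitution removes the inessential variables, so that we may suppose that $\nu(f)=n$. If $f$ is reducible over $\Q$, it is the product of a linear polynomial and a quadratic polynomial with at least $18$ essential variables. One factor has an integer zero, and hence a small one, by Lemma \ref{l:quad} below. If $f$ is irreducible over $\Q$ but not absolutely irreducible, then $\nu(f)\le3$. In proving Theorems \ref{t:poly} and \ref{t:exp} we may thus make the following standing assumption:
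\begin{equation}\label{eq:stand}
\text{$f$ is absolutely irreducible, $\nu(f)=n\ge19$, and $f(\ba)=0$ for some $\ba\in\Z^n$.}
\end{equation}

Let $\HH(\x)$ be the Hessian matrix of $C$ at $\x$, and let $r(\x)$ be its rank. Adapting the definitions in \cite{bernert,BDE}, we call $C$ \emph{$\psi$-good} if
\begin{equation}\label{eq:good}
\#\{\x\in\Z^n:|\x|\le H,\ r(\x)=r\}\le\kappa H^{n-15+r}
\end{equation}
for $0\le r\le n$ and $1\le H\le M^\psi$. The constant $\kappa=\kappa(n)$ is fixed in \S\ref{s:elem}. A subspace $Y\subset\Q^n$ is \emph{admissible} if $C$ vanishes on $Y$, and either $\dim Y\ge6$, or $\dim Y=5$ and $\nabla C$ vanishes on $Y$. The following dichotomy is proved in \S\ref{s:elem}.

\begin{pro}\label{p:geom}
Let $\psi\ge1$. Either $C$ is $\psi$-good and is not a multiple of the cube of a linear form, or there is an admissible subspace spanned by integer vectors of size at most $M^{c\psi}$.
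\end{pro}

In the first alternative we use the circle method. We will find $\bxi\in\R^n$ and $\varrho\ge M^{-c}$, with $|\bxi|,\varrho\le\frac12$, such that after a permutation of the variables
\begin{equation}\label{eq:xi}
C(\bxi)=0,\qquad|\partial_1C(\x)|\ge M^{-c}\quad\text{for }|\x-\bxi|\le\varrho.
\end{equation}
Fix a smooth function $\omega:\R\to[0,1]$, supported on $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$, and put $w(\x)=\prod_i\omega((x_i-\xi_i)/\varrho)$. For a positive integer $P$ let
$$
S(\alpha)=\sum_{\x\in\Z^n}w(\x/P)e(\alpha f(\x)),\qquad N(P)=\int_0^1S(\alpha)\,d\alpha.
$$
If $N(P)>0$ then $\Lambda(f)\le P$. Put $P_0=P^{1/10}$. The major arcs $\mathfrak M$ consist of the $\alpha$ modulo $1$ with $|\alpha-a/q|\le P_0P^{-3}$ for some $q\le P_0$ and $a\in\Z$, and $\mathfrak m$ is their complement. We also write
$$
S(a,q)=\sum_{\x\bmod q}e(af(\x)/q),\quad\mathcal A(q)=q^{-n}\sum_{\substack{a\bmod q\\(a,q)=1}}S(a,q),\quad\mathfrak S(P_0)=\sum_{q\le P_0}\mathcal A(q).
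$$
In the next three results we assume the first alternative of Proposition \ref{p:geom}, and that $M^c\le P\le M^\psi$ with $c$ sufficiently large. No constant depends on $\psi$. The proofs occupy \S\ref{s:minor}, \S\ref{s:major} and \S\ref{s:ss}.

\begin{pro}\label{p:minor}
We have $\int_{\mathfrak m}|S(\alpha)|\,d\alpha\le M^cP^{n-3-1/200}$.
\end{pro}

\begin{pro}\label{p:major}
There is a real number $\mathfrak I\ge M^{-c}$ such that
$$
\int_{\mathfrak M}S(\alpha)\,d\alpha=\mathfrak S(P_0)\mathfrak IP^{n-3}+O(M^cP^{n-7/2}).
$$
\end{pro}

\begin{pro}\label{p:ss}
We have $\mathfrak S(P_0)\ge M^{-c}(\log P)^{-c}$.
\end{pro}

The second alternative is handled by the following two results, proved in \S\ref{s:fib} and \S\ref{s:red}.

\begin{pro}\label{p:fib}
Suppose that there is a small admissible subspace. Then either $f$ has a small integer zero, or $C$ is reducible over $\Q$.
\end{pro}

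\begin{pro}\label{p:red}
Suppose that $C=LQ$, with $L$ a rational linear form. Then $\Lambda(f)\le\exp(M^c)$. If $Q$ is indefinite, then $f$ has a small integer zero.
\end{pro}

Theorems \ref{t:poly} and \ref{t:exp} now follow quickly. Let $\psi$ be an integer that is sufficiently large in terms of $n$, and take $P=M^\psi$. In the first alternative of Proposition \ref{p:geom}, Propositions \ref{p:minor}--\ref{p:ss} give $N(P)>0$, so that $\Lambda(f)\le M^\psi$. In the second alternative the subspace is small, because $\psi$ depends only on $n$, and Propositions \ref{p:fib} and \ref{p:red} complete the argument.

For Theorem \ref{t:lower} we combine the device in \eqref{eq:watson} with a Pell equation familiar from the work of Lagarias \cite{lagarias}. Let $D=5^{2k+1}$ with $k\ge1$, and take
$$
f=(D+1)X_1(1+X_2^2+\cdots+X_n^2)+X_2^2-DX_3^2+1.
$$
Since $|x_2^2-Dx_3^2+1|\le D(1+x_2^2+x_3^2)$, the integer zeros are the points with $x_1=0$ and $x_2^2-Dx_3^2=-1$. The latter equation means that $|x_2|+5^k|x_3|\sqrt5=(2+\sqrt5)^j$ for an odd $j\ge1$. By the binomial theorem, the coefficient of $\sqrt5$ on the right has the same $5$-adic valuation as $j$. Solutions therefore exist, and the least has $j=5^k$. Hence $\Lambda(f)\ge\frac12((2+\sqrt5)^{5^k}-1)$, which exceeds $\exp(\frac12\sqrt{D+1})$.

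\section{Elementary preliminaries}\label{s:elem}

We will use the following standard facts without further comment. Kernels and images of small matrices are small. The integer points of a small subspace have a basis that extends to a small basis of $\Z^n$, and a small linear system with an integer solution has a small one. Resultants, and suitably scaled factors, of small polynomials are small. The non-zero roots of a small polynomial in one variable, and the differences of its distinct roots, have modulus between $M^{-c}$ and $M^c$. A small absolutely irreducible polynomial remains so modulo all primes not dividing some small positive integer, by the theorem of Noether and Ostrowski.

Small polynomials with no common factor likewise remain coprime modulo all primes not dividing some small positive integer. They also remain coprime on the hyperplane $\ell=t$, where $\ell$ is small of degree one, once $|t|>M^c$. Indeed, for each variable, the ideal that they generate contains a small non-zero polynomial free of that variable, and it suffices that these polynomials remain non-zero.

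We next record what is needed about quadratic equations. A polynomial $q=A[\y]+\bb\cdot\y+d$ is said to have a \emph{linear variable} if $\bb$ is not in the image of $A$.

\begin{lemma}\label{l:quad}
Let $q=A[\y]+\bb\cdot\y+d$ be a small integer polynomial.
\begin{enumerate}
\item[(i)] If $q$ has an integer zero, then $\Lambda(q)\le\exp(M^c)$. If in addition $\nu(q)\ge3$, or $A=0$, or $q$ has a linear variable, then $\Lambda(q)\le M^c$.
\item[(ii)] If $q$ is locally soluble, it has a small integer zero in each of the following cases: $q$ has a linear variable; $A$ is indefinite of rank at least $5$; $A$ is positive semidefinite of rank at least $5$ and $q$ takes a real value below $-(2+\|A\|)^{c}$, for a suitable $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
If there is a linear variable, a small unimodular substitution turns $q=0$ into a congruence to a small modulus, and both assertions are clear. Otherwise a substitution depending only on $A$ reduces us to the case of a non-singular $A$, in $m$ variables say. Part (i) is then trivial for $m\le1$, and follows from Kornhauser's bound $(14\|q\|)^{5\|q\|}$ for $m=2$ \cite{korn2} and from the polynomial bounds of \cite{dietmann,korn5} for $m\ge3$.

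It remains to prove existence in (ii). This is due to Watson, in \cite{watsonI} for indefinite $A$ and in \cite{watsonD} for definite $A$. Since we need uniformity in $\bb$ and $d$ in the definite case, we recall why it holds. Let $-X^2$ be the minimum of $q$. In a box of side $(2+\|A\|)^cX$ about the centre of the ellipsoid, Weyl's inequality bounds the generating function at $a/k+\theta$ by
$$
O\big((2+\|A\|)^cX^{m+\ve}(k+kX^2|\theta|)^{-m/2}\big)\qquad(k\le X,\ |\theta|\le1/kX),
$$
independently of $\bb$ and $d$. As $m\ge5$, the classical asymptotic formula follows, with error $O((2+\|A\|)^cX^{m-2-1/c})$ and with singular integral at least $(2+\|A\|)^{-c}X^{m-2}$. Put $\Delta=2\det(2A)$. The local density is $1+O(p^{-3/2})$, and positive, for $p\nmid\Delta$. For $p\mid\Delta$ it is at least $|\Delta|_p^c$, because there is a zero with $|\nabla q|_p\ge|\Delta|_p^c$. To see this, suppose that the gradient at a given zero is smaller, add to that zero a primitive isotropic vector of $A$, and apply Hensel's lemma.
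\end{proof}

\begin{proof}[Proof of Proposition \ref{p:geom}]
If $C$ is a multiple of a cube, it vanishes on a small hyperplane, which is admissible. Suppose then that \eqref{eq:good} fails for some $r$ and $H$. We refine the argument of Davenport and Lewis \cite{DL} slightly.

At a point $\x$ with $r(\x)=r$, let $K=\ker\HH(\x)$. The tangent space at $\x$ to the scheme defined by the minors of order $r+1$ is
$$
T=\{\bv:\HH(\bv)[\y]=0\text{ for all }\y\in K\}.
$$
The points at which $\dim T\le n-15+r$ lie on components of dimension at most $n-15+r$, whose degrees have bounded sum by B\'ezout's theorem. These components contain $O(H^{n-15+r})$ integer points with $|\x|\le H$. We take $\kappa$ to exceed the implied constant. There is then an integer point with $|\x|\le H$, $r(\x)=r$ and $\dim T\ge n-14+r$. The space $Y=T\cap K$ is spanned by integer vectors of size at most $(MH)^c$, and
$$
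\dim Y\ge2n-14-\dim(T+K)\ge n-14\ge5.
$$
Let $\y\in Y$. For $\bv\in T$ we have $\HH(\bv)[\y]=0$, since $\y\in K$. For $\bv\in K$ we have $\HH(\bv)[\y]=\bv^T\HH(\y)\y=0$, since $\y\in T$. Thus $\nabla C(\y)$ is orthogonal to $T+K$, and in particular $C(\y)=0$. If $\dim Y=5$ then $T+K=\Q^n$, so that $\nabla C$ vanishes on $Y$. Hence $Y$ is admissible.
\end{proof}

Finally we justify \eqref{eq:xi}. If $C$ is not a multiple of a cube, there are bounded integer vectors $\bu,\bv$ such that $C(\bu+t\bv)$ has degree $3$ in $t$ and no triple root. This polynomial has a simple real root, of modulus at most $M^c$, at which its derivative has modulus at least $M^{-c}$. Rescaling the corresponding point gives $\bxi$, and we take for $\varrho$ a suitable negative power of $M$.

\section{The minor arcs}\label{s:minor}

We combine Weyl differencing with Heath-Brown's averaged form of van der Corput's method \cite{HB}. Let $\ve>0$ be sufficiently small in terms of $n$, and write $X\lesssim Y$ for $X\ll M^cP^{c\ve}Y$.

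By Dirichlet's theorem we have $\alpha=a/q+\theta$, with $(a,q)=1$, $q\le P^{6/5}$ and $q|\theta|\le P^{-6/5}$. We divide into $O(\log^2P)$ ranges
\begin{equation}\label{eq:range}
P^\lambda\le q<2P^\lambda,\qquad P^\mu\le\max(1,P^3|\theta|)<2P^\mu,
\end{equation}
and put $u=\lambda+\mu$. To cover $\mathfrak m$ it is enough to consider
$$
0\le\lambda\le\tfrac65,\qquad\mu\ge0,\qquad\tfrac1{11}\le u\le\tfrac95.
$$

Let $W(\x)=w(\x/P)$ and
$$
T_\h(\alpha)=\sum_\x W(\x+\h)W(\x)e\big(\alpha(f(\x+\h)-f(\x))\big).
$$
The usual squaring argument, with partial summation to remove the product weight, gives
\begin{equation}\label{eq:Th}
|T_\h(\alpha)|^2\ll P^{n+\ve}\,\#\{|\y|\le P:\|\alpha\HH(\h)\y\|\le P^{-1}\}.
\end{equation}
Here $\|\cdot\|$ is the distance to $\Z^n$. Davenport's shrinking lemma \cite[Lemma 12.6]{dav} states that for a real symmetric matrix $\Gamma$, $1\le Z\le P$ and $0<\delta\le P^{-1}$,
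\begin{equation}\label{eq:shrink}
\#\{|\y|\le P:\|\Gamma\y\|\le\delta\}\ll(P/Z)^n\,\#\{|\y|\le Z:\|\Gamma\y\|\le\delta Z/P\}.
\end{equation}
We also note that for an integer $k$,
\begin{equation}\label{eq:div}
\|\alpha k\|\le\delta<\frac1{2q}\ \text{ and }\ |\theta k|<\frac1{2q}\quad\Longrightarrow\quad q\mid k\ \text{ and }\ |\theta k|\le\delta.
\end{equation}

\begin{lemma}\label{l:weyl}
In the range \eqref{eq:range} we have $|S(\alpha)|\lesssim P^{n-\frac{15}8\min(u,3-u)}$.
\end{lemma}

\begin{proof}
Take $Z^2=M^{-c}P^{\min(u,3-u)}$, with $c$ large. We may assume that $Z\ge1$. Cauchy's inequality, \eqref{eq:Th} and two applications of \eqref{eq:shrink} give
$$
|S(\alpha)|^4\ll P^{4n+\ve}Z^{-2n}\,\#\{|\h|,|\y|\le Z:\|\alpha\HH(\h)\y\|\le Z^2P^{-3}\}.
$$
Each coordinate $k$ of $\HH(\h)\y$ is $O(MZ^2)$, so that \eqref{eq:div} applies. If $\mu=0$ then $|k|<q$ by our choice of $Z$. If $\mu>0$ then $|k|\le Z^2P^{-\mu}<q$. Thus $\HH(\h)\y=\mathbf0$. By \eqref{eq:good} there are $O(\sum_rZ^{n-15+r}Z^{n-r})$ such pairs, whence $|S(\alpha)|^4\ll P^{4n+\ve}Z^{-15}$.
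\end{proof}

\begin{lemma}\label{l:vdc}
Let $\beta=\max(\lambda/3,(u-1)/2)$. The range \eqref{eq:range} contributes $\lesssim P^{n-3-\min(E_1,E_2)}$ to $\int|S(\alpha)|\,d\alpha$, where
$$
E_1=\tfrac{15}2\beta-2\lambda-\tfrac12\mu,\qquad E_2=7\beta+\tfrac12-2\lambda-\mu.
$$
\end{lemma}

\begin{proof}
Note that $\beta\le\frac25$. Put $H=\lceil P^\beta\rceil$ and $\eta=(P^2H)^{-1}$. We average $S(\alpha)$ over shifts with $0\le h_1<P$ and $0\le h_2,\ldots,h_n<H$. By Cauchy's inequality,
$$
|S(\alpha)|^2\ll(P/H)^{n-1}\sum_\h\tau(\h)T_\h(\alpha).
$$
Here $0\le\tau(\h)\le1$, the sum is over $|h_1|<P$ and $|h_2|,\ldots,|h_n|<H$, and the right-hand side is non-negative.

Let $\alpha_0$ lie in the range \eqref{eq:range}. Let $\Phi\ge0$ be a Schwartz function which is at least $1$ on $[-1,1]$ and whose Fourier transform is supported on $[-1,1]$. If we integrate against $\Phi((\alpha-\alpha_0)/\eta)$, only terms with $|f(\x+\h)-f(\x)|\le P^2H$ survive. By \eqref{eq:xi} these have $|h_1|\le M^cH$. Therefore
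\begin{equation}\label{eq:ms}
\int_{|\alpha-\alpha_0|\le\eta}|S(\alpha)|^2\,d\alpha\ll1+\eta(P/H)^{n-1}\sum_{|\h|\le M^cH}\ \sup_{|\alpha-\alpha_0|\le P^\ve\eta}|T_\h(\alpha)|.
\end{equation}

Write $\alpha=a/q+\theta$ in the supremum, with the fraction belonging to $\alpha_0$. Then $|\theta|\ll P^{\mu-3}+P^{\ve-2-\beta}$. Let $Z=M^{-c}P^{2\beta-3\ve}$, with $c$ large. We claim that $|T_\h(\alpha)|\lesssim P^nZ^{-r(\h)/2}$, which is trivial if $Z<1$. By \eqref{eq:Th} and \eqref{eq:shrink}, it suffices to show that $|\y|\le Z$ and $\|\alpha\HH(\h)\y\|\le ZP^{-2}$ imply $\HH(\h)\y=\mathbf0$.

Let $k$ be a coordinate of $\HH(\h)\y$, so that $|k|\le M^{-1}P^{3\beta-3\ve}$. Since $2\beta+\lambda\le2$ and $3\beta+u\le3$, we can apply \eqref{eq:div}. If $3\beta\le\lambda+3\ve$ then $|k|<q$. Otherwise $\beta=(u-1)/2$ and $\mu>1-\beta+3\ve$, so that $|\theta|\ge\frac12P^{\mu-3}$. Then \eqref{eq:div} gives $|k|\le2ZP^{1-\mu}<q$. In both cases $k=0$, as claimed.

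Thus $|T_\h(\alpha)|\lesssim P^nH^{-r(\h)}$. By \eqref{eq:good}, the integral in \eqref{eq:ms} is $\lesssim P^{2n-3-15\beta}$. For each of the $O(P^{2\lambda})$ fractions $a/q$, the range of $\theta$ has measure $O(P^{\mu-3})$, and it is covered by $O(1+P^{\mu+\beta-1})$ intervals of length $\eta$. The lemma follows from Cauchy's inequality.
\end{proof}

The range \eqref{eq:range} has measure $O(P^{u+\lambda-3})$. If $u\le\frac85$ and $\lambda\le\frac35u$ we use Lemma \ref{l:weyl}, noting that
$$
\tfrac{15}8\min(u,3-u)-u-\lambda\ge\min\big(\tfrac{11}{40}u,\tfrac{13}{200}\big)\ge\tfrac1{40}.
$$
Otherwise we use Lemma \ref{l:vdc}. If $\lambda\ge\frac35u$ then $\mu\le\frac23\lambda$, and the inequality $\beta\ge\lambda/3$ gives $E_1\ge\lambda/6\ge\frac1{110}$ and $E_2\ge\frac12-\frac\lambda3\ge\frac1{10}$. If $u\ge\frac85$ then
$$
E_1\ge3\beta-\tfrac12u\ge u-\tfrac32,\qquad E_2\ge4\beta+\tfrac12-u\ge u-\tfrac32,
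$$
and both are at least $\frac1{10}$. This proves Proposition \ref{p:minor}.

\section{The major arcs}\label{s:major}

Put $f_P(\x)=P^{-3}f(P\x)$ and $I(\gamma)=\int w(\x)e(\gamma f_P(\x))\,d\x$. Splitting into residue classes and comparing each sum with an integral, we find that
$$
S(a/q+\theta)=q^{-n}S(a,q)P^nI(P^3\theta)+O(M^cP_0^2P^{n-1})
$$
on the major arcs. These are disjoint and have measure $O(P_0^3P^{-3})$. The formula in Proposition \ref{p:major} follows, with $\mathfrak I=\int_{|\gamma|\le P_0}I(\gamma)\,d\gamma$.

On the support of $w$ we have $|\partial_1f_P|\ge M^{-c}$, by \eqref{eq:xi}. Two integrations by parts give $I(\gamma)\ll M^c\gamma^{-2}$. Fourier inversion now shows that
$$
\mathfrak I=\int_{f_P=0}\frac{w(\x)}{|\partial_1f_P(\x)|}\,dx_2\cdots dx_n+O(M^cP_0^{-1}).
$$
If $(x_2,\ldots,x_n)$ is within a suitable distance $M^{-c}$ of $(\xi_2,\ldots,\xi_n)$, then $f_P=0$ has a root with $|x_1-\xi_1|\le\varrho/2$. Hence $\mathfrak I\ge M^{-c}$, which completes the proof of Proposition \ref{p:major}.

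\section{Cubic polynomials over local fields}\label{s:local}

Only \eqref{eq:stand} is assumed in this section. The first lemma is a local form of the result of Davenport and Lewis \cite{DL} on non-singular $p$-adic zeros.

\begin{lemma}\label{l:dense}
Let $G$ be a polynomial not divisible by $f$. Every zero of $f$ in $\Z_p^n$ is a limit of zeros at which $G\ne0$.
\end{lemma}

\begin{proof}
The zeros near a non-singular zero are Zariski dense in the hypersurface. It therefore suffices to approximate a singular zero by non-singular ones. Translating it to the origin, we have $f=Q+C$ for a quadratic form $Q$. If $Q=0$, then $C$ is non-degenerate in at least $10$ variables and so has a non-singular zero \cite[Chapter 18]{dav}, which we can scale down. If $Q$ has a non-singular zero, we apply the implicit function theorem to $t^{-2}f(t\x)=Q(\x)+tC(\x)$ as $t\to0$.

In the remaining case $Q$ has rank between $1$ and $4$. Choose coordinates $(\bu,\bv)$ in which $Q=Q(\bu)$ is non-singular. Suppose that $\beta=C(\mathbf0,\bv_0)\ne0$ for some $\bv_0$, and take $\bu_0$ with $\alpha=Q(\bu_0)\ne0$. Then
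$$
t^{-6}f(t^3\bu,t^2\bv)=Q(\bu)+C(\mathbf0,\bv)+O(t).
$$
The main term has the non-singular zero $(\alpha\beta^2\bu_0,-\alpha\beta\bv_0)$, and we argue as before. If instead $C(\mathbf0,\bv)$ vanishes identically, then every $(\mathbf0,\bv)$ is a zero of $f$. Were these all singular, we would have $f=\sum v_iq_i(\bu)+f(\bu,\mathbf0)$, with linearly independent quadratic forms $q_i$ in at most $4$ variables. This would force $n\le14$.
\end{proof}

The next lemma makes such statements quantitative.

\begin{lemma}\label{l:eff}
Let $F_1,\ldots,F_k,G$ be boundedly many small integer polynomials, and let $D$ be a small positive integer. Suppose that for each $p\mid D$ there is a solution of $F_1=\cdots=F_k=0$, $G\ne0$ over $\Z_p$. Then there are solutions $\ba_p$ with $\prod_{p\mid D}|G(\ba_p)|_p^{-1}\le M^c$.
\end{lemma}

\begin{proof}
Regard the vector $\boldsymbol\gamma$ of all the coefficients as a variable. Consider the condition on $(\boldsymbol\gamma,e)$ that there is a solution with $v_p(G)=e$. By Pas's elimination of valued field quantifiers \cite{pas1}, for all but finitely many $p$ this is equivalent to a fixed Boolean combination of conditions of two kinds. The first involve only the angular components of finitely many polynomials $\sigma(\boldsymbol\gamma)\in\Z[\boldsymbol\gamma]$. The second are Presburger conditions on $e$ and the $v_p(\sigma(\boldsymbol\gamma))$. The same holds for each remaining prime, with angular components of higher order \cite{pas2}.

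By quantifier elimination for Presburger arithmetic, the least non-negative solution of a fixed Presburger condition is bounded linearly in its parameters. The least possible $e$ is therefore $O(1+\sum v_p(\sigma(\boldsymbol\gamma)))$, the sum being over those $\sigma$ with $\sigma(\boldsymbol\gamma)\ne0$. The product in the lemma is then at most $(D\prod|\sigma(\boldsymbol\gamma)|)^c$.
\end{proof}

We turn to the primes modulo which a polynomial has a zero. A polynomial $g$ over $\Q$ is called \emph{anisotropic} if it has no rational zero and is a constant multiple of $N_{K/\Q}(L)$, where $L$ has degree one over a quadratic or cubic field $K$. We then put $K_g=K$. For all other $g$ we put $K_g=\Q$. A prime \emph{is a norm from} $K$ if it is the norm of an ideal of $K$.

\begin{lemma}\label{l:g}
Let $g$ be small, of degree $1$, $2$ or $3$. Then $K_g$ has small discriminant, and either
\begin{enumerate}
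\item[(a)] $g$ has an absolutely irreducible factor over $\Q$ of multiplicity one, or
\item[(b)] $g$ is a polynomial in at most three small linear forms.
\end{enumerate}
There is a small $D\ge1$ such that, for $p\nmid D$, the polynomial $g$ has a zero modulo $p$ if and only if $p$ is a norm from $K_g$. In case \textup{(a)} it has a non-singular zero modulo every $p\nmid D$.
\end{lemma}

\begin{proof}
In case (a) we use the Lang--Weil estimate. Otherwise $g$ is a multiple of a power of a linear polynomial, or a multiple of a norm $N_{K/\Q}(L)$, and so (b) holds. As $L$ is a factor of $g$, we may take $K$ to have a small defining polynomial and $L$ to have small coordinates. Any rational zeros of $g$ are given by a small linear system, and a small rational zero gives a zero modulo each $p\nmid D$. If $g$ is anisotropic, then $1$ is a small linear combination of the coordinates of $L$, so there is no zero modulo an inert prime $p\nmid D$. Every other $p\nmid D$ lies below a prime of degree one, modulo which $L$ has a zero.
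\end{proof}

The final lemma replaces a value taken at $\ba$, which may be enormous, by a small value with the same local properties.

\begin{lemma}\label{l:value}
Let $\phi,G$ be small integer polynomials, with $\deg\phi\in\{1,2\}$ and $f\nmid G$. Let $D,X_0$ be small positive integers, let $K$ be a number field of degree at most $3$ and small discriminant, and let $\sigma=\pm1$. If $K\ne\Q$, suppose that $\sigma\phi(\ba)>0$, and that each prime factor of $\phi(\ba)$ either divides $D$ or is a norm from $K$.

Then there is a small integer $t=\sigma t_0\varpi$ with the following properties. The integer $t_0\ge1$ is composed of primes dividing $D$. The number $\varpi>X_0$ is a prime, not dividing $D$, which is a norm from $K$. For $p\mid D$ there are $\ba_p\in\Z_p^n$ with $f(\ba_p)=0$ and $\phi(\ba_p)=t$, and $\prod_{p\mid D}|G(\ba_p)|_p^{-1}\le M^c$.
\end{lemma}

\begin{proof}
The polynomial $\phi$ is not constant on $f=0$, so some $2\times2$ minor $J$ of the Jacobian matrix of $(f,\phi)$ is not divisible by $f$. Lemmas \ref{l:dense} and \ref{l:eff} supply zeros $\bb_p$ of $f$ for which $\prod_{p\mid D}|(GJ\phi)(\bb_p)|_p^{-1}$ is small.

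When $K\ne\Q$ we can also arrange that $\phi(\bb_p)/\phi(\ba)$ is a sixth power in $\Q_p^*$. Indeed, by the Chinese remainder theorem there is a positive integer $e\le D^8$ such that $\phi(\ba)/e$ is a sixth power in $\Z_p$ for each $p\mid D$. This is an open condition on $\ba$. We may therefore apply Lemma \ref{l:eff} with the additional equation $\phi=ez^6$, in a new variable $z$.

Let $t_0=\prod_{p\mid D}|\phi(\bb_p)|_p^{-1}$ and $k=D\prod_{p\mid D}|(GJ^2)(\bb_p)|_p^{-1}$. By Hensel's lemma the points $\ba_p$ exist, with $|G(\ba_p)|_p=|G(\bb_p)|_p$, provided that
$$
\varpi\equiv\sigma\phi(\bb_p)/t_0\pmod{k\Z_p}\qquad(p\mid D).
$$
These conditions define a reduced residue class modulo $k$. It contains the norm of an ideal $\mathfrak a$ of $K$. This is trivial if $K=\Q$. Otherwise the class contains $t^*z^6$ for some positive integer $z$, where $t^*$ is the largest divisor of $|\phi(\ba)|$ coprime to $D$, and both $t^*$ and $z^6$ are norms of ideals.

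Every ideal in the narrow ray class of $\mathfrak a$ modulo $k$ has norm congruent to $N\mathfrak a$ modulo $k$. By the theorem of Weiss \cite{weiss}, made explicit by Thorner and Zaman \cite{TZ}, this ray class contains at least $M^{-c}X/\log X$ prime ideals of norm at most $X$, for all $X\ge M^c$. Only $O(X^{1/2}+X_0)$ of them have degree greater than one or norm at most $X_0$. Taking $X$ to be a suitable power of $M$, we obtain $\varpi$.
\end{proof}

\section{The truncated singular series}\label{s:ss}

We now prove Proposition \ref{p:ss}. Let $q\le P$, $(a,q)=1$ and $H=\lfloor q^{1/3}\rfloor$. Van der Corput differencing, followed by squaring, gives
$$
|S(a,q)|^2\le q^nH^{-n}\sum_{|\h|<H}\big(q^n\#\{\y\bmod q:\HH(\h)\y\equiv\mathbf0\}\big)^{1/2}.
$$
If $r(\h)=r$, the Smith normal form shows that the number of $\y$ is at most $q^{n-r}|\Delta|$, where $\Delta\ll(MH)^r$ is any non-zero minor of order $r$. The summand is thus at most $M^cq^nH^{-r}$. By \eqref{eq:good} we obtain $|S(a,q)|\le M^cq^{n-5/2}$. Hence there is a small $q_0$ such that
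\begin{equation}\label{eq:Aq}
|\mathcal A(q)|\le q^{-5/4}\qquad(q_0\le q\le P).
\end{equation}

We have no such bound for large $q$ in general, and we use the factorisation device of \cite{BDE}. Let $L$ be the least common multiple of the integers up to $P_0$. By grouping its prime power factors, we can write any divisor $q$ of $L$ as a product of pairwise coprime integers, of which one is less than $q_0$ and the others lie in $[q_0,q_0P_0]$. Since $\mathcal A$ is multiplicative and $|\mathcal A(q)|\le q$, it follows from \eqref{eq:Aq} that $|\mathcal A(q)|\le q_0^{9/4}q^{-5/4}$ for all $q\mid L$. Writing $\rho(q)$ for the number of zeros of $f$ modulo $q$, we deduce that
\begin{equation}\label{eq:euler}
\mathfrak S(P_0)=\prod_{p^k\|L}\frac{\rho(p^k)}{p^{k(n-1)}}+O(M^cP_0^{-1/4}).
\end{equation}

By \cite[Theorem 3]{BDE}, a non-degenerate cubic form over $\F_p$ in $s\ge10$ variables has at least $p^{s-1}-O(p^{s-2})$ zeros. Choose a small $D$, divisible by all primes up to a large constant, such that $f$ is non-degenerate and absolutely irreducible of degree $3$ modulo each $p\nmid D$. For these $p$ we apply the quoted result to the homogenisation of $f$, in its essential variables. Discarding the zeros at infinity and the singular zeros, we find that $f$ has at least $p^{n-1}(1-c/p)$ non-singular zeros modulo $p$. By Hensel's lemma, the primes $p\nmid D$ contribute at least $(\log P)^{-c}$ to the product.

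For $p\mid D$, Lemmas \ref{l:dense} and \ref{l:eff} give $p$-adic zeros at which $\partial_1f$ has valuation $e_p$, with $\prod_{p\mid D}p^{e_p}$ small. Hensel's lemma shows that the factor at $p$ is at least $p^{-(2e_p+1)(n-1)}$, whatever the value of $k$. These primes therefore contribute at least $M^{-c}$. Proposition \ref{p:ss} now follows from \eqref{eq:euler}.

\section{Fibrations into quadrics}\label{s:fib}

By a \emph{fibration} we mean a small integer polynomial of degree at most $3$ written as
\begin{equation}\label{eq:fib}
F(\x,\y)=A(\x)[\y]+\bb(\x)\cdot\y+d(\x),\qquad\x\in\Z^h,\quad\y\in\Z^m.
\end{equation}
We allow $h=0$. The entries of $A(\x)$ have degree at most one, and we write $A(\x+\bv)=A(\x)+A_\bv$. From now on $\rho$ denotes the generic rank of $A(\x)$.

The \emph{critical polynomials} are the entries of $\bb$ when $\rho=0$, and the $3\times3$ minors of $2A$ when $\rho\ge3$. If an odd prime $p$ does not divide all their values at $\x$, then the fibre $F(\x,\cdot)$ has a non-singular zero modulo $p$. We say that $F$ is \emph{regular} if its critical polynomials are not all zero and have no common factor, and if for every $p$ it has a zero over $\Z_p$ with $\nabla_\y F\ne\mathbf0$.

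\begin{lemma}\label{l:prog}
Let $F$ be regular. There is a non-zero form $\Theta(\x)$ of bounded degree with the following property. Let $\bv$ be a small integer vector with $\Theta(\bv)\ne0$, and let $G(\x)$ be a non-zero small polynomial. Then there are a small integer point $\x_0$ with $G(\x_0)\ne0$, and a residue class to a small modulus, such that $F(\x_0+j\bv,\cdot)$ is locally soluble for all $j$ in this class.
\end{lemma}

\begin{proof}
Let $\Delta_1$ be a non-zero critical polynomial, with leading form $\Theta$. Let $\Delta_2$ be a bounded integer combination of the critical polynomials that is coprime to $\Delta_1$. Let $E(\x)$ be the resultant in $j$ of $\Delta_1(\x+j\bv)$ and $\Delta_2(\x+j\bv)$, or $E=\Delta_1$ if this is constant. Then $E$ is a non-zero small polynomial. Put $D=6|\Theta(\bv)|$.

We apply Lemma \ref{l:eff} to the conditions $F=0$ and $\bu\cdot\nabla_\y F\ne0$, with auxiliary variables $\bu$. Together with Hensel's lemma, this gives a residue class of $\x$ on which the fibres have zeros over $\Z_p$ for all $p\mid D$. Its modulus $k$ is small and composed of primes dividing $D$. Choose a small $\x_0$ in this class with $E(\x_0)G(\x_0)\ne0$. We require that $k\mid j$. For each prime $p\nmid D$ dividing $E(\x_0)$, we also fix $j$ modulo $p$ so that $p\nmid\Delta_1(\x_0+j\bv)$. No prime $p\nmid D$ then divides both $\Delta_1$ and $\Delta_2$ at $\x_0+j\bv$, and the lemma follows.
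\end{proof}

\begin{lemma}\label{l:const}
Let $F$ be regular and of degree $3$, with $A$ constant. Suppose that $\rho\ge5$, or that some fibre has a linear variable. Then $F$ has a small integer zero.
\end{lemma}

\begin{proof}
We use Lemmas \ref{l:prog} and \ref{l:quad}(ii). If some fibre has a linear variable, take $G=\bk\cdot\bb(\x)\ne0$ for a small $\bk\in\ker A$, and choose $j$ with $G(\x_0+j\bv)\ne0$. If $A$ is indefinite and $\rho\ge5$, any small locally soluble fibre will do.

Otherwise we may assume that $A$ is positive semidefinite, and that $\bb(\x)=2A\y(\x)$ for a polynomial map $\y(\x)$ into the image of $A$. The real minimum of the fibre is $-R(\x)$, where $R(\x)=A[\y(\x)]-d(\x)$. If $\deg\bb=2$, then $R$ is a quartic with non-negative leading form. If $\deg\bb\le1$, then $d$ and $R$ have degree $3$. In either case there is a bounded $\bv$ with $\Theta(\bv)\ne0$ at which the leading form of $R$ is positive. It remains to take $j$ of the size of a large power of $M$.
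\end{proof}

Suppose now that $f$ itself is written as a fibration, with
\begin{equation}\label{eq:kind}
\rho=0\text{ and }m\ge2,\qquad\text{or}\qquad\rho\ge5.
\end{equation}
The greatest common divisor of the critical polynomials is then a power of a small integer polynomial $\ell(\x)$ of degree one. If $\rho=0$, this is because the entries of $\bb$ are linearly independent and have degree at most $2$. If $\rho\ge5$, it is because a general line cannot contain two points at which $A(\x)$ has rank at most $2$. When the divisor is trivial, $\ell$ may be chosen arbitrarily, and $f$ is regular by Lemma \ref{l:dense}. In general we have to pass to a hyperplane section.

\begin{lemma}\label{l:sect}
Assume \eqref{eq:kind}, and let $g$ be the restriction of $f$ to $\ell=0$. Either $f$ has a small integer zero, or for any small $X_0$ there is a small integer $t$, with $|t|>X_0$, such that the restriction of $f$ to $\ell=t$ is a regular fibration of the same generic rank. If $g$ is anisotropic then $t$ has the sign of $\ell(\ba)$. Otherwise its sign may be prescribed.
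\end{lemma}

\begin{proof}
Write $f=\ell q+g$, extending $g$ to $\Q^n$ by a small linear projection. If $g$ is constant then it is non-zero, and $\ell(\ba)$ is small and non-zero. On the hyperplane $\ell=\ell(\ba)$, the polynomial $f$ is quadratic with at least $n-2$ essential variables. Lemma \ref{l:quad}(i) then gives a small zero.

Suppose that $g$ is not constant. In case (b) of Lemma \ref{l:g} there is a small subspace $V$, of codimension at most $4$, along which $\ell$ and $g$ are constant. The map $\bv\mapsto\partial_\bv q$ is injective on $V$, since $\partial_\bv f=\ell\,\partial_\bv q$. If $\bv$ is in the kernel of the quadratic part of $q$ restricted to $V$, then $\partial_\bv q$ lies in the space of $V$-invariant polynomials of degree at most one, which has dimension at most $5$. This quadratic part therefore has rank at least $n-9\ge3$.

Choose a small $D$, divisible by $6$, by all relevant denominators, and by the integer in Lemma \ref{l:g}. We also require that modulo each $p\nmid D$ the polynomial $\ell$ is non-constant, the rank just computed is at least $3$, and the critical polynomials have no common factor other than powers of $\ell$. If $g$ is anisotropic then $\ell(\ba)\ne0$, and $g$ has a zero modulo every prime $p\nmid D$ dividing $\ell(\ba)$. We may therefore apply Lemma \ref{l:value} with $\phi=\ell$, $G=\partial f/\partial y_1$ and $K=K_g$, obtaining $t=\sigma t_0\varpi$. After increasing $X_0$, we may assume that on $\ell=t$ the generic rank is unchanged, the critical polynomials are coprime, and $f$ is coprime to $G$.

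It remains to find $p$-adic zeros with $\ell=t$ and $\nabla_\y f\ne\mathbf0$. For $p\mid D$ they are given by Lemma \ref{l:value}. For $p\nmid D\varpi$, some critical polynomial is not identically zero on $\ell=t$ modulo $p$, and this suffices.

For $p=\varpi$ it is enough to find a non-singular zero of the restriction of $f$, since we can then move it slightly to make $G\ne0$. In case (a) we lift a non-singular zero of $g$ modulo $\varpi$. In case (b) we take $\z\in\Z_\varpi^n$ with $\ell(\z)=t$ and $\varpi\mid g(\z)$. Then $g(\z)/t\in\Z_\varpi$, and the equation $q(\z+\bv)=-g(\z)/t$ has a non-singular solution $\bv$ in $V$ over $\Z_\varpi$.

In particular the hyperplane $\ell=t$ contains integer points. A small affine parametrisation of these gives the required fibration.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:fib}]
After a small unimodular substitution the admissible subspace is $\x=\mathbf0$, and $f$ has the shape \eqref{eq:fib}. Either $m\ge6$, or $m=5$ and $A$ is constant. Let $s$ be the dimension of the space of matrices $A_\bv$.

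\emph{Case 1: $\rho\le m-2$.} Choose a bounded $\x_0$ at which $A$ has rank $\rho$. As this rank is maximal, every form $A(\x)$ vanishes on $\ker A(\x_0)$. Taking this kernel as the space of fibre variables, we write $f$ as a fibration with $\rho=0$ and $m\ge2$. Lemmas \ref{l:sect} and \ref{l:prog} give either a small zero or a small, locally soluble linear equation. The latter has a small solution.

In the remaining cases $\rho\ge m-1$.

\emph{Case 2: $s=0$.} Here $f$ is regular, by Lemma \ref{l:dense}. Either $\rho\ge5$, or $\rho=4$ and $m=5$. In the latter event some fibre has a linear variable, since $\nu(f)=n$. Lemma \ref{l:const} applies.

\emph{Case 3: $s\ge2$.} Now $\rho\ge5$. By Lemma \ref{l:quad}(ii), it suffices to find a small locally soluble fibre that is indefinite of rank at least $5$. We use Lemma \ref{l:prog}, with $G$ a non-zero minor of order $5$.

Suppose first that $f$ is regular. There are bounded $\y,\y'$ for which $A_\bv[\y]$ and $A_\bv[\y']$ are independent linear forms in $\bv$. Choose a small $\bv$ with $A_\bv[\y]>0>A_\bv[\y']$ and $\Theta(\bv)\ne0$. The fibre over $\x_0+j\bv$ is then suitable once $j>M^c$.

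If $f$ is not regular, we pass to the section given by Lemma \ref{l:sect}. Since $A(\x)$ has rank at most $2$ on $\ell=0$, so has $A_\bv$ for every $\bv$ parallel to this hyperplane. As $s\ge2$, we can choose such a $\bv$ with $A_\bv\ne0$ and $\Theta(\bv)\ne0$. The form $A(\x_0)$ has rank at least $5$, so it does not vanish on $\ker A_\bv$. There are thus small $\y,\y'$ such that $A(\x_0+j\bv)[\y]$ is a non-zero constant, while $A(\x_0+j\bv)[\y']$ is a non-constant function of $j$. We take $j$ of the appropriate sign, with $|j|>M^c$.

\emph{Case 4: $s=1$.} Again $\rho\ge5$. We may assume that $A(\x)=A_0+x_1A_1$, and that $\ell$ depends only on $x_1$. The section given by Lemma \ref{l:sect} has constant $A$, and it has degree $3$ unless $x_1\mid C$. By Lemma \ref{l:const}, either $f$ has a small zero or $C$ is reducible.
\end{proof}

\section{Reducible cubic parts}\label{s:red}

It remains to prove Proposition \ref{p:red}. We take coordinates $(x,\y)$ in which $C=xQ$, so that $f$ is a fibration with $h=1$ and $m=n-1\ge18$. By Cases 1 and 2 above we may assume that
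$$
A(x)=A_0+xA_1,\qquad A_1\ne0,\qquad\rho\ge17.
$$
Here $A_1[\y]=Q(0,\y)$. The sections in Lemma \ref{l:sect} are now single fibres. By Lemma \ref{l:quad}(ii), we obtain a small zero if such a fibre is indefinite or has a linear variable.

This disposes of the case in which $A_1$ is indefinite. It also disposes of the case in which $A_0$ and $A_1$ have a common kernel vector $\bk\ne\mathbf0$, since then $\bk\cdot\bb(x)=\partial_\bk f$ is a non-zero polynomial in $x$. Changing the sign of $x$ if necessary, we may suppose that $A_1$ is positive semidefinite and that there is no common kernel. We take $\ell$ to have positive leading coefficient.

Suppose that $A_1\bk=\mathbf0$ for a small $\bk\ne\mathbf0$, so that $A_0\bk\ne\mathbf0$. If $A_0[\bk]=0$, then every $A(x)$ is indefinite. If not, $A(x)$ is indefinite when $|x|>M^c$ and $xA_0[\bk]<0$. We are therefore finished unless $g$ is anisotropic and $\ell(\ba)A_0[\bk]>0$. Since $\deg g\le2$, an anisotropic $g$ is an irreducible quadratic polynomial in a single linear form. Writing $A'$ for the quadratic part of $g$, we are left with two cases:
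\begin{enumerate}
\item[(I)] $A_1$ is positive definite.
\item[(II)] $g$ is anisotropic, $A'$ has rank one, $A_1$ is positive definite on $\ker A'$, and $\ker A_1$ is spanned by a vector $\bk$ with $\ell(\ba)A'[\bk]>0$.
\end{enumerate}

In case (I) we make a new choice of $\ell$, and hence of $g$ and $A'$. Let $\lambda_1\le\cdots\le\lambda_m$ be the roots of $\det A(x)$, which are real. We take $\ell$ to be a positive integer multiple of $x-\lambda$, with integer coefficients, so that $A'=A(\lambda)$. The small rational number $\lambda$ is chosen as follows.

If $\lambda_6<\lambda_{m-5}$, take $\lambda$ between these two numbers and different from all the roots. Then $A'$ is non-singular, with at least six positive and six negative squares. Six applications of Meyer's theorem and Cassels' bound \cite{cassels} give a small subspace $U$ of dimension $6$ on which $A'$ vanishes. The form $A'$ does not vanish on the orthogonal complement of $U$, since $m-6>m/2$.

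If $\lambda_6=\lambda_{m-5}$, this root has multiplicity at least $8$, while every other root has multiplicity at most $5$. It is therefore rational. We take it for $\lambda$, and put $U=\ker A'$.

In case (II) we keep $\ell$, and put $U=\ker A'$ and $\bv=\bk$. Thus, unless $A'=0$, we have in both cases a small subspace $U$ and a small vector $\bv$ such that
\begin{equation}\label{eq:U}
\dim U\ge6,\qquad A'|_U=0,\qquad A_1|_U>0,\qquad\bv^TA'U=0,\qquad A'[\bv]\ne0.
\end{equation}

For small vectors $\bth,\bth_0$ we may use $\ell$ and $\z=\y-\ell\bth-\bth_0$ as rational coordinates, and write
$$
f=\ell\,q(\ell,\z)+g(\z).
$$
The quadratic part of $q$ is a positive multiple of $Q$. Let $(\ell^*,\z^*)$ be the coordinates of $\ba$, and put $s^*=-q(\ell^*,\z^*)$, so that $g(\z^*)=\ell^*s^*$. We will look for zeros of $f$ on which $q$, rather than $\ell$, takes a fixed value.

\begin{lemma}\label{l:par}
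Assume \eqref{eq:U}. Let $\sigma$ be the sign of $s^*$ if $g$ is anisotropic, and let $\sigma=1$ otherwise. Suppose that
\begin{equation}\label{eq:inf}
q\big(g(\z_0+j\bv)/s,\ \z_0+j\bv\big)\to-\infty\qquad(j\to\infty),
\end{equation}
for every $\z_0$ and every $s$ of sign $\sigma$. Then $f$ has a small integer zero.
\end{lemma}

\begin{proof}
After scaling $f$, we may assume that $q$ and $g$ have integer coefficients in the original variables. Let $\partial_1,\partial_2,\ldots$ be the derivatives along a small basis $\bu_1,\bu_2,\ldots$ of $U\cap\Z^m$. If they all annihilate $g$, put $G=\partial_1q$. Otherwise we may assume that $\partial_1g\ne0$, and we put $G=\partial_1g\,\partial_2q-\partial_2g\,\partial_1q$. In both cases $G$ is the derivative of $q$ in a direction in $U$ along which $g$ is constant. It is non-zero, because the $\partial_ig$ are constant along $U$ and $A_1$ is definite there. As $\deg G\le2$, we have $f\nmid G$.

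Choose a small even $D$, divisible by the integer in Lemma \ref{l:g}, such that for $p\nmid D$ the change of coordinates is invertible over $\Z_p$ and the quadratic part of $q$ is non-singular on $U$ modulo $p$. If $g$ is anisotropic, the identity $g(\z^*)=\ell^*s^*$ shows that $s^*\ne0$, and that its prime factors not dividing $D$ are norms from $K_g$. We apply Lemma \ref{l:value} with $\phi=-q$ and $K=K_g$. This gives a small integer $s=\sigma t_0\varpi$, and for $p\mid D$ points $\ba_p$ at which $q=-s$ and $g=s\ell$, with $\prod_{p\mid D}|G(\ba_p)|_p^{-1}$ small.

By the Chinese remainder theorem and Lemma \ref{l:g}, there is a small $\z_0\in\Z[1/D]^m$ with $\varpi\mid g(\z_0)$, which agrees with the $\z$-coordinate of each $\ba_p$ to any prescribed small modulus. Replace $\bv$ by a sufficiently divisible small multiple, and put
$$
\z_j=\z_0+j\bv,\qquad\ell_j=g(\z_j)/s.
$$
For every integer $j$, the point $(\ell_j,\z_j)$ is then integral at each $p\nmid D$. At each $p\mid D$ it is close enough to $\ba_p$ to be integral and to satisfy $|q+s|_p<|G|_p^2$. In particular it is an integer point in the original coordinates.

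Let $U'=\{\bu\in U:\bu\cdot\nabla g(\z_0)=0\}$, which is small and has dimension at least $5$. By \eqref{eq:U} we have $g(\z_j+\bu)=s\ell_j$ for all $\bu\in U'$. It thus suffices to solve
$$
q(\ell_j,\z_j+\bu)+s=0,\qquad\bu\in U'\cap\Z^m.
$$
This equation is soluble over $\Z_p$ for $p\mid D$, by Hensel's lemma. It is soluble for $p\nmid D$ because its quadratic part has rank at least $4$ modulo $p$. The quadratic part is positive definite and independent of $j$, while the constant term is a small polynomial in $j$ that tends to $-\infty$. Lemma \ref{l:quad}(ii) therefore applies when $j$ is a suitable power of $M$.
\end{proof}

Suppose that $Q$ is indefinite and $A'\ne0$. Then $Q$ is negative at some small vector, which must have $x\ne0$. We can thus choose $\bth$ so that the coefficient of $\ell^2$ in $q$ is negative. The left-hand side of \eqref{eq:inf} is then a quartic in $j$ with negative leading coefficient, and Lemma \ref{l:par} gives a small zero.

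We may now assume that $A'=0$ or that $Q$ is positive semidefinite. We choose $\bth$ and $\bth_0$ so that
\begin{equation}\label{eq:normal}
q=B[\z]-R(\ell),
\end{equation}
where $B$ is a positive multiple of $A_1$ and $\deg R\le2$. In case (I) this is done by completing the square. In case (II) the vector $(0,\bk)$ lies in the kernel of the semidefinite form $Q$, so that $\bth$ can be chosen to remove the terms $\ell z_i$. Adding $\tau\bk$ to $\bth$ preserves this, and changes the constant $\partial_\bk q$ by $2\tau A'[\bk]$. We can therefore make this constant zero, and then remove the linear terms in $\z$ by the choice of $\bth_0$. When $Q$ is semidefinite, the coefficient of $\ell^2$ in $R$ is non-positive.

If $\ell^*$ is small, we apply Lemma \ref{l:quad}(i) to the fibre through $\ba$, and obtain $\Lambda(f)\le\exp(M^c)$. When $A'=0$ this fibre has rank $0$ or $m$, so that we even obtain a small zero. We may thus assume that $|\ell^*|$ exceeds any convenient fixed power of $M$. The number $s^*$ has small denominator, and by \eqref{eq:normal}
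\begin{equation}\label{eq:star}
s^*=g(\z^*)/\ell^*=R(\ell^*)-B[\z^*].
\end{equation}
Note that every solution of the system
\begin{equation}\label{eq:pair}
g(\z)=s^*\ell,\qquad B[\z]-R(\ell)=-s^*
\end{equation}
is a zero of $f$, and that $\ba$ is one such solution.

In case (I) we have $|s^*|\le\frac12B[\z^*]+1$, since $\ell^*$ is large. Hence
\begin{equation}\label{eq:size}
B[\z^*]\le2R(\ell^*)+2.
\end{equation}
If $A'=0$, then $\deg g\le1$ and $|\z^*|\le M^c|\ell^*|$, so that $s^*$ is small. The system \eqref{eq:pair} then consists of a linear equation and a quadratic one, which has rank at least $m-1$ on the solutions of the first. Lemma \ref{l:quad}(i) gives a small zero. This completes the proof for indefinite $Q$.

Now let $Q$ be semidefinite, still in case (I). Then \eqref{eq:size} forces $\deg R\le1$ and $|\z^*|^2\le M^c|\ell^*|$, so that $s^*$ is again small. If $R$ is constant then $\z^*$ is small, and fixing $\z=\z^*$ makes \eqref{eq:pair} linear. If $\deg R=1$, the second equation in \eqref{eq:pair} expresses $\ell$ as a small quadratic polynomial $L(\z)$. For a suitable small $k$, the point $(L(\z),\z)$ is integral in the original coordinates for all $\z\in\z^*+k\Z^m$, and this class has a small representative. On it, $g(\z)=s^*L(\z)$ is a small soluble equation of degree at most $2$. Lemma \ref{l:quad}(i) gives $\Lambda(f)\le\exp(M^c)$.

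Finally, consider case (II). Here $s^*\ne0$, so that $g(\z^*)=\ell^*s^*$ is large in modulus. As $g$ is a quadratic polynomial in one linear form, $g(\z^*)$ has the sign of $A'[\bk]$, which is that of $\ell^*$. Thus $s^*>0$, and \eqref{eq:star} gives $R(\ell^*)>0$. It follows that $\deg R\le1$.

If $\deg R=1$, its leading coefficient has the sign of $A'[\bk]$. Since $B\bk=\mathbf0$, condition \eqref{eq:inf} then holds for $\bv=\bk$ and all $s>0$, and Lemma \ref{l:par} gives a small zero. If $R$ is constant, then $s^*$ and $B\z^*$ are small, by \eqref{eq:star}. On the affine subspace $B\z=B\z^*$, the system \eqref{eq:pair} reduces to a single small quadratic equation, and Lemma \ref{l:quad}(i) gives $\Lambda(f)\le\exp(M^c)$ once more. This completes the proof of Proposition \ref{p:red}.

\end{document}
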